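\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hu}{Hu}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\td}{tr.deg}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
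\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\triv}{\mathrm{triv}}

\title[Semistable reduction in large characteristic]{Semistable reduction over higher-dimensional bases in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the semistable reduction conjecture of Abramovich and Karu in positive and mixed characteristic, when the residue characteristics exceed an explicit bound depending only on the dimensions of the base and the fibre. The main step shows that, after an alteration of the base, the family is birational to a family of curves over a projective space with everywhere tame monodromy.
\end{abstract}
\maketitle

\section{Introduction}
Log regularity in the sense of Kato \cite{Kato} combines two conditions of a very different nature: the log scheme is t-flat, and its logarithmic strata are regular \cite[\S 3]{Lodh}. The first can be arranged by toric means, through Gabber's flattening theorem. The second cannot, because the strata of a log blowup of an fs log scheme are smooth over the original ones (\emph{loc.\ cit.}). Finding models that satisfy both, and finding them in families, is the basic existence problem of logarithmic geometry.

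The sharpest form of the problem is the conjecture of Abramovich and Karu \cite[0.2]{AK}, stated in all characteristics in \cite[Conjecture 1.1]{ALT}. It predicts that every family becomes semistable after an alteration of the base and a \emph{birational} modification of the total space. We prove it for large residue characteristics.

\begin{theorem*}
Let $B$ be an integral separated scheme of dimension $b$, of finite type over an excellent ring of dimension at most $2$. Let $X\to B$ be a separated dominant morphism of finite type, with $X$ integral and with geometrically integral generic fibre of dimension $d$. Let $Z\subsetneq X$ be closed. Assume that every residue characteristic of $B$ is zero or greater than
\[ N(d,b):=100\,((d+2)!)^2\,(b+2d)^d. \]
Then there are a projective alteration $B'\to B$ and a projective birational morphism from a scheme $X'$ to the main component of $X\times_BB'$ with the following properties.
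\begin{enumerate}[label=\normalfont(\roman*)]
\item $X'$ and $B'$ are regular, and carry strict normal crossings divisors $\partial X'$ and $\partial B'$.
\item $(X',\partial X')\to(B',\partial B')$ is semistable. In particular, it is log smooth and flat, with geometrically reduced fibres.
\item $\partial X'$ contains the inverse image of $Z$.
\end{enumerate}
\end{theorem*}

The bound does not involve the degree or any other invariant of the family. The theorem says nothing about small residue characteristics, and the modification may change smooth fibres.

In characteristic zero, the case of a one-dimensional base is in \cite{KKMS}. Over higher-dimensional bases, Abramovich and Karu \cite{AK} obtained a total space with toric singularities, and Adiprasito, Liu and Temkin \cite{ALT} obtained a regular one. In arbitrary characteristic, de Jong \cite{dJ97} treated relative curves. In higher relative dimension, the results of de Jong, Gabber, Illusie and Temkin \cite{dJ97,ILO,Temkin} require an alteration of the total space. Birational statements for large $p$, with a bound depending on the variety, appear in \cite{AdJ} and, for hyperbolic polycurves over a trait, in \cite{Saito}. Recently, a proof of resolution of singularities over perfect fields of characteristic large relative to the dimension was sketched in \cite{JS}, building on the methods of Jung and Bogomolov--Pantev. That result corresponds to the case in which $B$ is a point, for which we claim no priority. We do not use it.

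Our concern is a base of arbitrary dimension. This case does not follow formally from statements over valuation rings: semistable models are not canonical, and models found near different points of the base need not even share a generic fibre. We therefore construct one fibration in curves that is tame at all valuations simultaneously (Theorem \ref{tamefibration}). With such a fibration, the induction of de Jong and Abramovich--de Jong \cite{dJ96,AdJ} only ever takes quotients by tame actions, and Gabber's modification theorem applies to these.

The fibration comes from a flat model whose fibres have singularities bounded in terms of $d$ alone (Theorem \ref{bounded}). Three classical ideas go into its construction. The first is Albanese's method of projecting from singular points (see \cite[Chapter 2]{Kollar}). The second is the use of geometric invariant theory to find good limits, due to Mumford and Gieseker \cite{Mumford}. The third is Seshadri's way of eliminating strictly semistable points \cite{Ses72}. We apply them to a logarithmic version of the Hurwitz form \cite{Sturmfels} as well as to the Chow form, since multiplicities alone do not control monodromy.

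\subsection*{Overview}
In \S\ref{systems} we choose a linear system on the geometric generic fibre and estimate the weights of its Chow and Hurwitz forms. In \S\ref{models} we extend it over an alteration of the base. In \S\ref{fibrations} we show that badly singular curve sections of the resulting model occur only in high codimension, and we obtain the tame fibration by avoiding them. The main theorem is deduced in \S\ref{reduction}.

\subsection{Conventions and notation}
Fix an excellent ring $A$ of dimension at most $2$. A \emph{base} is an integral quasi-projective $A$-scheme $B$, and $K$ denotes its function field. Alterations of bases are projective. Given a proper closed subset of $B$, there is a regular alteration on which its inverse image lies in a strict normal crossings divisor (\cite[5.15]{dJ97}, \cite[1.2.5]{Temkin}). When we alter $B$, we extend scalars in all data over $K$ without changing notation.

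The phrase ``characteristic $p>n$'' includes characteristic zero, in which case conditions of the form $m<p$ only require $m$ to be finite.

Log schemes are fs. A regular scheme with a strict normal crossings divisor carries the associated log structure, and $X_{\triv}$ is the locus where the log structure of $X$ is trivial. A morphism of such regular log schemes is \emph{semistable} if it is log smooth and each map of characteristic monoids $\mathbb{N}^r\to\mathbb{N}^n$ sends the basis vectors to sums over pairwise disjoint sets of basis vectors. Its local equations are thus $\pi_i=\prod_{j\in I_i}t_j$.

In \S\S\ref{systems}--\ref{fibrations} we assume $d\geq2$ and put
\[ \kappa:=9(d+2)\,d!,\qquad \mu:=d\kappa^2+1. \]

\section{Linear systems}\label{systems}
In this section $k$ is an algebraically closed field of characteristic $p>\kappa$.

\subsection{Resultants}
Let $\cK/k$ be a function field of dimension $r$. A \emph{system} is a finite-dimensional $k$-subspace $V$ of a one-dimensional $\cK$-vector space. On a sufficiently high normal projective model of $\cK$, a nonzero system generates an invertible sheaf $L_V$. Following \cite{KK}, we write
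\[ [V_1,\dots,V_r]:=L_{V_1}\cdots L_{V_r}. \]
This index is additive in each argument with respect to products of systems. It is increasing in each argument, since the $L_V$ are nef. Exponents inside the brackets denote repeated arguments.

Let $Y$ be an integral projective variety of dimension $r$, and let $V_0,\dots,V_r$ be base point free spaces of sections of line bundles on $Y$. The \emph{resultant} $\Res$ is an equation for the direct image in $\prod V_i$ of the incidence variety $\{(y,\sigma):\sigma_0(y)=\dots=\sigma_r(y)=0\}$. It has degree $\delta_i:=[(V_j)_{j\neq i}]$ in $\sigma_i$. For general $\sigma_1,\dots,\sigma_r$, it is proportional, as a function of $\sigma_0$, to the product of the values of $\sigma_0$ at their common zeros.

The next lemma is a mixed version of the estimates for Chow weights in \cite{Mumford}.

\begin{lemma}\label{reslemma}
For each $i$, let $(V_i(t))_{t\geq0}$ be an increasing exhaustive filtration of $V_i$, and let $k_i\geq1$ be an integer. Put $\delta_i(t):=[(V_j(t))_{j\neq i}]$ if all of $V_0(t),\dots,V_r(t)$ are nonzero, and $\delta_i(t):=0$ otherwise. Then there are $\sigma_i\in\sum_t\ep^{k_it}V_i(t)[\ep]$ such that
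\[ \ord_\ep\Res(\sigma_0,\dots,\sigma_r)\leq\sum_{t\geq0}\sum_{i=0}^rk_i(\delta_i-\delta_i(t)). \]
\end{lemma}
\begin{proof}
On $Y\times\PP^1$, with coordinate $\ep$ on $\PP^1$, consider the systems
\[ U_i(n):=\sum_{t\leq n}V_i(t)\cdot\langle\ep^{k_it},\ep^{k_it+1},\dots,\ep^{k_in}\rangle. \]
Let $u(n):=[U_0(n),\dots,U_r(n)]$, taken to be $0$ if one of the systems vanishes. We have $U_i(n+1)\supset U_i(n)\cdot\langle1,\dots,\ep^{k_i}\rangle$, and $U_i(n)$ restricts to $V_i(n)$ on a general fibre over $\PP^1$. Monotonicity and additivity give
\[ u(n+1)\geq u(n)+\sum_ik_i\delta_i(n). \]
Take $n$ such that $V_i(n)=V_i$ for all $i$, and take general $\sigma_i\in U_i(n)$. Then $\Res(\sigma_0,\dots,\sigma_r)$ is a nonzero polynomial in $\ep$ of degree at most $n\sum k_i\delta_i$. The $\sigma_i$ have $u(n)$ common zeros on $Y\times\mathbb{G}_m$, counted with multiplicity. By the projection formula, the polynomial has $u(n)$ nonzero roots. Its order at $0$ is therefore at most $n\sum k_i\delta_i-u(n)$.
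\end{proof}

\subsection{Albanese's method}
Let $\cK/k$ have dimension $d$, and let $T\subset\cK^*$ be finite. For $w_0,\dots,w_d\in\cK$, put
\[ J(w_0,\dots,w_d):=\sum_i(-1)^iw_i\,dw_0\wedge\dots\wedge\widehat{dw_i}\wedge\dots\wedge dw_d\in\Omega^d_{\cK/k}. \]
This expression is alternating, and it is multiplied by $f^{d+1}$ when all $w_i$ are multiplied by $f$. For a system $W\subset\cK$, let $J(W)$ be the span of $J(W^{d+1})$. It is nonzero if and only if the rational map $\varphi_W$ defined by $W$ is generically finite and separable onto its image.

Suppose $J(W)\neq0$. Let $X_W$ be the normalisation in $\cK$ of the image of $\varphi_W$. For a divisorial valuation $E$ of $\cK/k$, let $\ord_EW$ and $\ord_EJ(W)$ be the least orders of the elements of these systems. Put
\[ \deg_WE:=E\cdot L_W^{d-1},\qquad r_W(E):=\ord_EJ(W)-(d+1)\ord_EW\geq0. \]
We have $\deg_WE>0$ exactly when $E$ is a prime divisor of $X_W$. Let $D_W$ be the sum of those prime divisors $E$ of $X_W$ for which $r_W(E)>0$, or $\ord_Ef\neq0$ for some $f\in T$. Define
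\[ \alpha(W):=[W^d],\qquad\beta(W):=[J(W),W^{d-1}],\qquad\theta(W):=\deg_WD_W. \]

Let $W'\subset W$ with $J(W')\neq0$. If $\ord_EW'=\ord_EW$, then $\deg_{W'}E$ is the self-intersection index of the restriction of $W'$ to $E$, and so $\deg_{W'}E\leq\deg_WE$. Let $\theta(W,W')$ be the sum of $\deg_{W'}E$ over the components $E$ of $D_W$ with $\ord_EW'=\ord_EW$. The \emph{loss}
\[ \ell(W,W'):=(\alpha(W)-\alpha(W'))+(\beta(W)-\beta(W'))+(\theta(W)-\theta(W,W')) \]
is a sum of three nonnegative terms.

\begin{proposition}\label{albanese}
There is a system $W\subset\cK$ with $J(W)\neq0$ such that every subspace $W'\subset W$ satisfies one of the following.
\begin{enumerate}[label=\normalfont(\roman*)]
\item $J(W')\neq0$ and $\ell(W,W')\leq\kappa\codim W'$.
\item $\alpha(W)+\beta(W)+\theta(W)\leq\kappa\codim W'$.
\end{enumerate}
\end{proposition}

The proof uses the function $\Theta:=2\alpha+2\beta+\theta$.

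\begin{lemma}\label{potential}
If $W'\subset W$ and $J(W')\neq0$, then $\ell(W,W')\leq\Theta(W)-\Theta(W')$.
\end{lemma}
\begin{proof}
Let $E$ be a component of $D_{W'}$. If $\ord_EW'=\ord_EW$ and $\ord_EJ(W')=\ord_EJ(W)$, then $E$ is a component of $D_W$ and is counted in $\theta(W,W')$. Hence $\theta(W')-\theta(W,W')$ is at most
\[ \sum_E(\ord_EW'-\ord_EW)\deg_{W'}E+\sum_E(\ord_EJ(W')-\ord_EJ(W))\deg_{W'}E. \]
The first sum equals $[W,W'^{\,d-1}]-\alpha(W')\leq\alpha(W)-\alpha(W')$. The second equals $[J(W),W'^{\,d-1}]-\beta(W')\leq\beta(W)-\beta(W')$. Rearranging gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{albanese}]
Choose a normal projective model $Y$ of $\cK$ and a very ample divisor $L$ on it. Put $W_0:=H^0(Y,mL)$ and $n_0:=\dim W_0$. As $m\to\infty$,
\[ n_0\sim\frac{m^dL^d}{d!},\qquad\alpha(W_0)=m^dL^d,\qquad\beta(W_0)=(K_Y+(d+1)mL)\cdot(mL)^{d-1}, \]
and $\theta(W_0)=O(m^{d-1})$. Thus $\Theta(W_0)/n_0\to(2d+4)\,d!$, and $\Theta(W_0)\leq\kappa n_0/4$ for large $m$.

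Call $W\subset W_0$ \emph{large} if $\dim W\geq n_0/2$. We claim that, for large $m$, every large $W$ has $J(W)\neq0$. Suppose the image of $\varphi_W$ had dimension less than $d$. Then a general member $Y'\in|L|$ would dominate it, and we would get $\dim W\leq h^0(Y',mL)\leq m^{d-1}L^d+d$, which is impossible. So the image has dimension $d$, and its degree is at least $\dim W-d$. The degree of $\varphi_W$ is then at most $m^dL^d/(n_0/2-d)$. This tends to $2\,d!<\kappa$, so $\varphi_W$ is separable.

Choose a large $W$ minimising $\Theta(W)-\kappa\dim W$. Comparison with $W_0$ gives $\Theta(W)\leq\Theta(W_0)$ and $\dim W\geq3n_0/4$. If $W'\subset W$ is large, then (i) follows from minimality and Lemma \ref{potential}. Otherwise $\kappa\codim W'\geq\kappa n_0/4\geq\Theta(W)$, which gives (ii).
\end{proof}

\subsection{Chow and Hurwitz forms}\label{forms}
Fix $W$ as in Proposition \ref{albanese}, and put $X:=X_W$ and $D:=D_W$. We regard $W$ as a base point free space of sections of the ample bundle $L_W$ on $X$. Let $\Ch$ be the resultant on $W^{d+1}$. For a prime divisor $E\subset X$, let $\Ch_E$ be the resultant of $E$, viewed as a polynomial on $W^d$.

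The incidence variety $I:=\{(x,s)\in X\times W^d:s(x)=0\}$ is normal, and $I\to W^d$ is proper and generically \'etale. The \emph{Hurwitz form} $\Hu$ is an equation for the direct image of the sum of the ramification divisor and the inverse image of $D$. Put
\[ H(s_0,s):=\Ch(s_0,s)\Hu(s),\qquad(s_0,s)\in W\times W^d. \]

An increasing exhaustive filtration $(W(t))_{t\geq0}$ defines a lattice $\Lambda:=\sum_t\ep^tW(t)[[\ep]]$. The \emph{weight} $\wt F$ of a nonzero polynomial $F$ on $W^n$ is the least value of $\ord_\ep F$ on $\Lambda^n$. Equivalently, it is the least total weight of a monomial of $F$ in a basis adapted to the filtration. It is additive in products. The weights of such a basis have sum $\sum_t\codim W(t)$.

\begin{theorem}\label{weight}
For every filtration of $W$, we have $\wt H\leq d\kappa^2\sum_t\codim W(t)$.
\end{theorem}

We need two lemmata.

\begin{lemma}\label{fixedpart}
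For every prime divisor $E\subset X$, we have $r_W(E)+1\leq\kappa$.
\end{lemma}
\begin{proof}
Let $x\in E$ be general. Let $W'\subset W$ be the hyperplane of sections vanishing at $x$, and let $s_0\in W\setminus W'$. The ideal of $\cO_{X,x}$ generated by $W'/s_0$ has multiplicity at most $[W^d]-[W'^{\,d}]$. This is at most $\kappa$ in both cases of Proposition \ref{albanese}. So $d$ general elements $t_1,\dots,t_d$ of $W'/s_0$ define a finite map of complete local rings of degree at most $\kappa<p$. It is tamely ramified along $E$, with index at most $\kappa$. Thus $r_W(E)\leq\ord_E(dt_1\wedge\dots\wedge dt_d)\leq\kappa-1$.
\end{proof}

Let $\Res(j;s)$ be the resultant of the systems $J(W),W,\dots,W$, computed on a normal model dominating $X$ on which $J(W)$ generates an invertible sheaf.

\begin{lemma}\label{diagonal}
Let $j$ lie in the $k[[\ep]]$-span of $J(\Lambda^{d+1})$, and let $\sigma\in\Lambda^d$. Then
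\[ \wt\Res(J(s_0,s);s)\leq\ord_\ep\Res(j;\sigma). \]
\end{lemma}
\begin{proof}
Let $(s_0,s)$ be the tuple whose coordinates in a basis of $\Lambda$ are indeterminates. Let $v$ be the corresponding Gauss valuation over $k((\ep))$, extended to an algebraic closure. The left side equals $v(\Res(J(s_0,s);s))$, and the right side is at least $v(\Res(j;s))$. By the product formula for the resultant, it is enough to prove that
\[ v(J(s_0,s)(x))\leq v(j(x)) \]
at every common zero $x$ of $s$. Such an $x$ lies over the generic point of $X$.

Let $O_x$ be the valuation ring of $v$ on the field $k((\ep))(x)$, and let $k_x$ be its residue field. Then $\td(k_x/k)\leq d$. Write $\Lambda\otimes O_x=O_xw\oplus\Lambda'$, where $\Lambda'$ is the kernel of evaluation at $x$. The form $J(\cdot)(x)$ vanishes on $\Lambda'^{\,d+1}$. So $j(x)$ is an $O_x$-linear combination of the coefficients of the multilinear form $F:=J(w,\cdot)(x)$ on $\Lambda'^{\,d}$.

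Let $n:=\dim W$. The reduction of $s$ has transcendence degree $dn$ over $k$, hence at least $d(n-1)$ over $k_x$. It is therefore a generic point of $(\Lambda'\otimes k_x)^d$. It follows that $v(F(s))$ is the least valuation of a coefficient of $F$. Finally, the reduction of $s_0$ is independent of that of $s$, so the $w$-coordinate of $s_0$ is a unit. Hence $v(J(s_0,s)(x))=v(F(s))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight}]
Over the smooth locus of $X$, we have $J(s_0,s)=s_0\,ds_1\wedge\dots\wedge ds_d$ on $W\times I$, and the second factor defines the ramification divisor of $I\to W^d$. The fixed part of $J(W)$ on $X$ is $\sum r_W(E)E$. Taking direct images, we find, up to a scalar,
\[ H(s_0,s)=\Res(J(s_0,s);s)\prod_{E\subset D}\Ch_E(s)^{r_W(E)+1}. \]
Apply Lemma \ref{reslemma} to $\Res$, using the filtration $J(W(t))$ with $k_0=d+1$ in the first argument and $W(t)$ with $k_i=1$ in the others. The resulting $\sigma_0$ lies in the span of $J(\Lambda^{d+1})$, so Lemma \ref{diagonal} applies to it. Apply Lemma \ref{reslemma} also to each $\Ch_E$, using the restrictions of the $W(t)$ to $E$ and all $k_i=1$.

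Together with Lemma \ref{fixedpart}, this bounds $\wt H$ by a sum over $t$. If $W':=W(t)$ satisfies Proposition \ref{albanese} (i), then the $t$-th term is at most
\[ (d+1)(\alpha(W)-\alpha(W'))+d(\beta(W)-\beta(W'))+d\kappa(\theta(W)-\theta(W,W')), \]
which is at most $d\kappa\,\ell(W,W')$. If $W'$ satisfies (ii), then the term is at most $d\kappa(\alpha(W)+\beta(W)+\theta(W))$. In both cases it is at most $d\kappa^2\codim W'$.
\end{proof}

\section{Bounded models}\label{models}

\subsection{Branch divisors and frames}
Let $V$ be a reduced projective scheme of pure dimension $d$ over an algebraically closed field, with an effective $(d-1)$-cycle $D$. Let $\eta:\tilde V\to V$ be the normalisation. Suppose that functions $t=(t_1,\dots,t_d)$ on an open subset of $V$ define a generically \'etale map to $\mathbb{A}^d$. On that open subset, put
\[ R(t):=\eta_*\dv(dt_1\wedge\dots\wedge dt_d)+2\sum_{\xi}\operatorname{length}\big((\eta_*\cO_{\tilde V}/\cO_V)_\xi\big)[\xi]+D, \]
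where $\xi$ runs over the points of codimension one. This is an effective cycle. Its support lies in the union $Z(t)$ of $D$ and the locus where $t$ is not \'etale.

A finite, generically \'etale morphism $\pi:V\to\PP^d$ is flat in codimension one, so it has a discriminant divisor. Let $\Br(\pi)$ be the sum of this divisor and $\pi_*D$. The discriminant of the normalisation is the norm of the different, and passing to an order multiplies it by the square of the index. So over an affine chart on which $\pi$ is given by $t$, we have
\begin{equation}\label{pushbranch}
\Br(\pi)=\pi_*R(t).
\end{equation}

\begin{definition}
Let $x\in V$ be a closed point. A \emph{frame} at $x$ is a system of parameters $t=(a;h)=(a_1,\dots,a_{d-1};h)$ of $\cO_{V,x}$ such that, near $x$, the curve $\Gamma=\{a=0\}$ meets $Z(t)$ at most in $x$. We denote by $e(t)$ the multiplicity of the ideal $(t)$, and by $\lambda(t)$ the intersection multiplicity of $R(t)$ with $a_1,\dots,a_{d-1}$ at $x$.
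\end{definition}

The curve $\Gamma$ of a frame is generically reduced. Hence $e(a;h)=\sum_\gamma\ord_\gamma h$, where $\gamma$ runs over the branches of $\Gamma$ at $x$.

\begin{lemma}\label{exchange}
Let $(a;h)$ be a frame at $x$, and let $a'$ be obtained by multiplying the $a_i$ by units. Let $g\in\mathfrak{m}_x$ have order less than $p$ on every branch of $\Gamma$. Then $(a';g)$ is a frame, and $\lambda(a';g)\leq\lambda(a;h)+e(a';g)$.
\end{lemma}
\begin{proof}
Let $u$ be the ratio of the top forms $da'_1\wedge\dots\wedge da'_{d-1}\wedge dg$ and $da_1\wedge\dots\wedge da_{d-1}\wedge dh$. It is regular at the generic points of $\Gamma$, and its restriction to $\Gamma$ is a unit times $dg/dh$. Since $\ord_\gamma dg=\ord_\gamma g-1$ is finite, $(a';g)$ is a frame.

We have $R(a';g)=R(a;h)+\dv u$. Write $u$ as a quotient of two elements of $\cO_{V,x}$ that are invertible at the generic points of $\Gamma$. The associativity formula for multiplicities shows that $\dv u$ contributes $\sum_\gamma\ord_\gamma(dg/dh)\leq\sum_\gamma\ord_\gamma g$.
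\end{proof}

A \emph{reduced family} over a regular base $B$ is a pair $(\cX,\cD)$ as follows. The scheme $\cX$ is flat and projective over $B$, its fibres are geometrically reduced of pure dimension $d$, and its generic fibre is geometrically normal and geometrically integral. The closed subscheme $\cD\subset\cX$ is flat over $B$ of pure relative dimension $d-1$. We equip each geometric fibre of $\cX$ with the cycle of the fibre of $\cD$.

\begin{lemma}\label{relativebranch}
Let $(\cX,\cD)$ be a reduced family and $U$ a smooth $B$-scheme. Let $\pi:\cX_U\to\PP^d_U$ be finite, and generically \'etale on every fibre. Then the divisors $\Br(\pi_u)$ are the geometric fibres of a relative effective Cartier divisor $\Br(\pi)\subset\PP^d_U$.
\end{lemma}
\begin{proof}
Take the sum of the discriminant divisor of $\pi$ and $\pi_*[\cD_U]$. It is Cartier because $\PP^d_U$ is regular, and it contains no fibre. By the fibrewise criterion, $\pi$ is flat over every point of codimension at most one in a fibre. The discriminant commutes with base change at such points. The formation of $\pi_*[\cD_U]$ also commutes with restriction to fibres, since $\cD$ is flat and direct images commute with Gysin maps.
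\end{proof}

\subsection{Extension over the base}
The bounds in the next result are independent of $\dim B$.

\begin{theorem}\label{bounded}
Let $B$ be a base with residue characteristics $p>\mu$. Let $\cK$ be the function field of a geometrically integral $K$-variety of dimension $d$, and let $T\subset\cK^*$ be finite. After a regular alteration of $B$, there are a reduced family $(\cX,\cD)$ with function field $\cK$ and a relatively ample line bundle $\cL$ on $\cX$ with the following properties.
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\cD_K$ is geometrically reduced, and the elements of $T$ are units on $\cX_K\setminus\cD_K$.
\item Let $x$ be a closed point of a geometric fibre $V$. There are $s_0,\dots,s_d\in H^0(V,\cL)$ with $s_0(x)\neq0$ such that $t=(s_1/s_0,\dots,s_d/s_0)$ is a frame at $x$ with $e(t)\leq\mu$ and $\lambda(t)\leq\mu$.
\end{enumerate}
\end{theorem}

We use the reduced fibre theorem in the following form. Let $\cX$ be integral and projective over a base, with geometrically normal and geometrically integral generic fibre. Then, after a normal alteration of the base, the normalisation of the main component of $\cX$ is flat with geometrically reduced fibres.\footnote{After flattening, \cite[Theorem 2.1$'$]{BLR} gives a finite modification with these properties over a covering made of modifications and flat quasi-finite morphisms. Refine this covering by a Zariski covering of a normal alteration. By Serre's criterion the modification is then normal, so it is the normalisation.} We also need a lemma, whose idea is taken from \cite{Ses72}.

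\begin{lemma}\label{seshadri}
Let $G=\mathrm{SL}_n$ act linearly on a polarised projective $\mathbb{Z}$-scheme $P$, and let $z\in P(K)$ be stable. After an alteration of $B$, the image of $z$ in $[P^{ss}/G]$ extends to a morphism $B\to[P^{ss}/G]$.
\end{lemma}
\begin{proof}
Let $\mathrm{Fl}$ be the flag scheme of $G$. Polarise $P\times\mathrm{Fl}$ by $\cO(q)\boxtimes\cO(\chi)$, where $\chi$ is a regular dominant weight. The weight polytope of a geometric point, for the diagonal torus, has the form $q\Pi+\Pi'$. Here $\Pi$ belongs to a fixed finite set of polytopes. The vertices of $\Pi'$ are Weyl conjugates of $\pm\chi$, and its edges are parallel to roots. The normal fans of all these polytopes therefore have a common refinement with finitely many rays, independent of $q$ and $\chi$. The Hilbert--Mumford criterion need only be tested on these rays, for all translates of the point.

Choose $\chi$ with no conjugate orthogonal to one of the rays, and then choose $q$ large. All the Hilbert--Mumford numbers to be tested are then nonzero, and each has the sign of its $P$-part whenever that part is nonzero. So the semistable locus $Q\subset P\times\mathrm{Fl}$ equals the stable locus, and
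\[ P^s\times\mathrm{Fl}\subset Q\subset P^{ss}\times\mathrm{Fl}. \]
By geometric invariant theory over $\mathbb{Z}$ \cite{Ses77,Alper}, the stack $[Q/G]$ is proper with finite diagonal. It receives a finite surjection from a scheme $S$ by \cite[2.7]{EHKV}. Choose a flag, and lift the pair consisting of $z$ and this flag to a point of $S$ over a finite extension of $K$. Take its closure in $B\times S$ and apply Chow's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Apply \S\ref{systems} over an algebraic closure of $K$. After an alteration, $W$, $X$, $D$ and $H$ are defined over $K$. Choose a basis of $W$, and put $n:=\dim W$. Theorem \ref{weight}, for the filtration with $W(0)=0$ and $W(1)=W$, shows that $q:=\mu n-\deg H$ is positive.

Let $P$ be the product of the projective space of $n\times n$ matrices and the projective space of forms of degree $\deg H$ on $(\mathbb{Z}^n)^{d+1}$. Polarise $P$ by $\cO(q,1)$, and let $\mathrm{SL}_n$ act on both factors by precomposition. Given a one-parameter subgroup, subtract its least weight from all its weights. This gives integers $w_i\geq0$, and so a filtration. The Hilbert--Mumford number of a point $(\iota,F)$ is then
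\[ q\wt\iota+\wt F-\mu\sum_iw_i, \]
where $\wt\iota\geq0$, with equality if $\iota$ is invertible. The point is semistable if this number is always at most $0$. It is stable if the number is negative for all nontrivial subgroups. Since $\mu>d\kappa^2$, Theorem \ref{weight} shows that $(\mathrm{id},H)$ is stable.

By Lemma \ref{seshadri}, after an alteration $W$ extends to a vector bundle $\cW$ on $B$ with the following property. Locally on $B$, a multiple of $H$ extends to a form on $\cW^{d+1}$ whose geometric fibres $\bar H$ are nonzero and satisfy
\begin{equation}\label{semistable}
\wt\bar H\leq\mu
\end{equation}
for every filtration consisting of a hyperplane followed by the whole space. This property survives further alterations.

Let $\cX$ be the normalisation in $\cK$ of the closure of $\varphi_W(X)$ in $\PP(\cW)$. Let $\varphi:\cX\to\PP(\cW)$ be the resulting finite morphism, put $\cL:=\varphi^*\cO(1)$, and let $\cD$ be the closure of $D$. By the reduced fibre theorem and flattening, we may assume that $B$ is regular and $(\cX,\cD)$ is a reduced family. Property (i) holds by the definition of $D$.

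Since $\cX$ is flat, $\Ch$ extends locally to a form whose fibres are the resultants $\overline{\Ch}$ of the fibres of $\cX$. By Gauss's lemma, $\Hu$ extends as well, and $\bar H=\overline{\Ch}\cdot\overline{\Hu}$. So both factors satisfy \eqref{semistable}.

Let $x$ be a closed point of a geometric fibre $V$, and let $y:=\varphi(x)$. Let $\bar W$ be the fibre of $\cW$, and use the hyperplane $W'\subset\bar W$ of sections vanishing at $y$. The weight of $\overline{\Ch}$ is the intersection number on $V\times\mathbb{A}^1$, over $\ep=0$, of $d+1$ elements of the ideal $(\mathfrak{m}_y,\ep)$. Hence
\begin{equation}\label{multbound}
\sum_{x'\in\varphi^{-1}(y)}e(\mathfrak{m}_y\cO_{V,x'})\leq\wt\overline{\Ch}\leq\mu.
\end{equation}
Taking $x$ general, we see that $\varphi$ has degree at most $\mu<p$ on each component of $V$. So $d+1$ general elements of $\bar W$ define a finite, generically \'etale map $V\to\PP^d$.

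Let $U\subset\cW^{d+1}$ be the open set of tuples defining such maps. On the generic fibre, the definition of $\Hu$ shows that the branch divisor of $(s_0:\dots:s_d)$ has the equation
\[ \Hu(s_1-y_1s_0,\dots,s_d-y_ds_0)=0 \]
on $\mathbb{A}^d_U$. Neither this divisor nor the divisor of Lemma \ref{relativebranch} has a component that is vertical over $B$. So the same equation holds on every fibre.

Return to an arbitrary $x$. Choose $s_0\in\bar W$ and $s=(s_1,\dots,s_d)\in W'^{\,d}$ general. They span a general subspace of dimension $d+1$, so they define a point $\pi$ of $U$. By the displayed equation, $\Br(\pi)$ has multiplicity $\wt\overline{\Hu}\leq\mu$ at the origin. After a general linear change of $s$, the line $y_1=\dots=y_{d-1}=0$ meets $\Br(\pi)$ with that multiplicity at the origin. We may also assume that $\pi$ is \'etale over the generic point of this line. Then $t:=s/s_0$ is a frame at $x$, and $\lambda(t)\leq\mu$ by \eqref{pushbranch} and the projection formula. Finally, $(t)$ is a reduction of $\mathfrak{m}_y\cO_{V,x}$, so $e(t)\leq\mu$ by \eqref{multbound}.
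\end{proof}

\section{Tame fibrations}\label{fibrations}
Let $B$ be a base of dimension at most $b$, with residue characteristics $p>N(d,b)$. Put
\[ c:=b+2d,\qquad\nu:=dc^d\mu. \]
Since $d^2\kappa^2\leq81((d+2)!)^2$, we have $\nu+1\leq N(d,b)<p$.

\subsection{Good curve sections}\label{goodsection}
Let $(\cX,\cD,\cL)$ be as in Theorem \ref{bounded}. Choose $m\geq c$ such that $\cL^m$ is the cube of a relatively very ample bundle, and such that its direct image $\cH$ on $B$ is locally free and commutes with base change. Let $\ell\subset\PP^d$ be the line $y_1=\dots=y_{d-1}=0$.

\begin{definition}
A geometric point $a$ of $\cH^{d-1}$, with corresponding fibre $V$ of $\cX$, is \emph{good} if there are $h_0,h_1\in H^0(V,\cL^m)$ such that
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\pi=(h_0:a_1:\dots:a_{d-1}:h_1)$ is a finite morphism $V\to\PP^d$, \'etale over the generic point of $\ell$;
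\item $\ell$ meets $\Br(\pi)$ with multiplicity at most $\nu$ at every point.
\end{enumerate}
\end{definition}

Goodness depends only on the span of the $a_i$. By Lemma \ref{relativebranch}, conditions (i) and (ii) are open in $(a,h_0,h_1)$. So the good points form an open subset of $\cH^{d-1}$.

\begin{proposition}\label{codimension}
In every geometric fibre of $\cH^{d-1}\to B$, the complement of the good locus has codimension at least $c-d$.
\end{proposition}
\begin{proof}
Let $V/k$ be the fibre of $\cX$, and put $\bar\cH:=H^0(V,\cL^m)$. Let $a$ be the generic point of an irreducible closed subset of $\bar\cH^{d-1}$ of codimension less than $c-d$. View it over an algebraically closed field $k'\supset k$. We must show that $a$ is good.

Let $x\in V(k')$ be a common zero of the $a_i$. Let $k_0\subset k'$ be the algebraic closure of $k(x)$, and let $k_j$ be that of $k_0(a_1,\dots,a_j)$. Since $\td(k_0/k)\leq d$, we have
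\begin{equation}\label{deficiency}
\td(k_j/k_{j-1})>\dim\bar\cH-c\qquad(1\leq j\leq d-1).
\end{equation}
Choose $s_0$ and a frame $t$ at $x$, defined over $k_0$, as in Theorem \ref{bounded} (ii). We identify sections of $\cL^m$ with functions by dividing by $s_0^m$. Then $t_i,t_i^2,\dots,t_i^c$ are linearly independent elements of $\bar\cH\otimes k_0$.

\begin{claim*}
Let $u$ be one of the $t_i$. Using a complement to $\langle u,\dots,u^c\rangle$ defined over $k_0$, write $a_j=a_j'+\sum_{l=1}^c\phi_lu^l$. Let $\gamma$ be a branch of a curve at $x$, defined over the algebraic closure of $k_{j-1}(a_j')$, on which $u$ is not identically zero. Then $\ord_\gamma a_j\leq c\ord_\gamma u$.
\end{claim*}

Indeed, the inequality $\ord_\gamma(a_j'+\sum\phi_lu^l)>c\ord_\gamma u$ is a system of affine linear equations in $\phi$ over that field. It has at most one solution, because a nonzero combination of $u,\dots,u^c$ has order at most $c\ord_\gamma u$. If it held, then $\phi$ would be algebraic over $k_{j-1}(a_j')$, contrary to \eqref{deficiency}.

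We now replace the $t_j$ by the $a_j$, one at a time. Put $u_0:=t_d$ and $u_j:=t_j$ for $j\geq1$. We show by induction on $j\leq d-1$ that
\[ \tau_j:=(a_1,\dots,a_j,t_{j+1},\dots,t_{d-1};u_j) \]
is a frame with $e(\tau_j)\leq c^j\mu$ and $\lambda(\tau_j)\leq(1+jc)c^j\mu$. This holds for $\tau_0=t$.

For $j\geq1$, put $z:=(a_1,\dots,a_{j-1},t_{j+1},\dots,t_{d-1})$, so that $\tau_{j-1}=(z,t_j;u_{j-1})$ up to order. Apply the claim with $u=u_{j-1}$ to the branches of $\{z=t_j=0\}$. The orders of $a_j$ on these branches have sum at most $c^j\mu<p$. By Lemma \ref{exchange}, $\tau':=(z,t_j;a_j)$ is a frame with
\[ e(\tau')\leq c^j\mu,\qquad\lambda(\tau')\leq\lambda(\tau_{j-1})+c^j\mu. \]

Next take $u=t_j$ in the claim. Adding a polynomial in $t_j$ to $a_j$ changes $\tau'$ by an automorphism of $\mathbb{A}^d$. So $Z(\tau')$ is defined over $k_{j-1}(a_j')$. Since $\tau'$ is a frame, $Z(\tau')\cap\{z=0\}$ has dimension at most one at $x$, and $t_j$ vanishes identically on none of its branches. The claim gives $\ord_\gamma a_j\leq c\ord_\gamma t_j$ on each of them. It follows that $\tau_j=(z,a_j;t_j)$ is a frame, and clearly $e(\tau_j)=e(\tau')$. The intersection of $R(\tau')=R(\tau_j)$ with $z$ is an effective $1$-cycle supported on these branches. Intersecting it with $a_j$ and with $t_j$ gives $\lambda(\tau_j)\leq c\lambda(\tau')$. This completes the induction.

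So at every point $x$ of $\Gamma:=\{a=0\}$ we have a frame $\tau_{d-1}=(a;u_{d-1})$. In particular, $\Gamma$ is a curve. Outside a finite set $S$, it is smooth, lies in the smooth locus of $V$, and misses $\cD$.

Choose $h_0,h_1$ general over $k'$, and put $h:=h_1/h_0$. The bundle $\cL^m$ separates subschemes of length $4$. A dimension count therefore shows that $h|_\Gamma$ has only simple ramification outside $S$, and that its ramification points and the points of $S$ all have distinct images. In particular, condition (i) holds. A simple ramification point contributes $1$ to $\ell\cdot\Br(\pi)$. At $x\in S$, the function $h-h(x)$ has the least possible positive order on each branch, so the sum of these orders is at most $e(\tau_{d-1})$. By \eqref{pushbranch} and Lemma \ref{exchange}, the contribution of $x$ is at most
\[ \lambda(\tau_{d-1})+e(\tau_{d-1})\leq(2+(d-1)c)c^{d-1}\mu\leq\nu.\qedhere \]
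\end{proof}

\subsection{Tame monodromy}
Let $C$ be a smooth projective geometrically connected curve over a field $F$ in which $3$ is invertible, and let $\Delta\subset C$ be an \'etale divisor. The \emph{monodromy field} of $(C,\Delta)$ is the smallest Galois extension of $F$ that splits $\Delta$ and the $3$-torsion of the Jacobian of $C$.

\begin{theorem}\label{tamefibration}
Let $\cK$ be the function field of a geometrically integral $K$-variety of dimension $d$, and let $T\subset\cK^*$ be finite. After an alteration of $B$, there is a purely transcendental subfield $F=K(y_1,\dots,y_{d-1})$ of $\cK$ with the following properties.
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\cK$ is the function field of a smooth projective geometrically connected curve $C/F$.
\item The elements of $T$ are units outside an \'etale divisor $\Delta\subset C$ of degree at least $3$.
\item Let $O$ be a discrete valuation ring whose fraction field $F'$ contains $F$, and suppose that $\Spec F'\to B$ extends to $\Spec O$. Then the monodromy field of $(C,\Delta)_{F'}$ is tamely ramified over $O$.
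\end{enumerate}
\end{theorem}

We use two results on log regular schemes. The first is the purity theorem of Kato and Mochizuki \cite[3.3]{Mochizuki}. Let $Y$ be log regular, and consider a finite \'etale cover of $Y_{\triv}$ that is tame at the generic points of the boundary. Then the normalisation of $Y$ in this cover is Kummer \'etale over $Y$. The second is due to Nakayama \cite[0.1.1]{Nakayama}. Let $Y$ be proper and log smooth over a henselian trait with its canonical log structure. Then wild inertia acts trivially on the cohomology of the geometric generic fibre of $Y_{\triv}$, with finite coefficients of invertible order.

\begin{lemma}\label{tamecurve}
Let $O$ be a strictly henselian discrete valuation ring with fraction field $F$ and residue characteristic $p>\nu+1$. Let $(C,\Delta)$ be as above, and let $h:C\to\PP^1_F$ be finite and separable. Suppose that the normalisation $\cC$ of $\PP^1_O$ in $C$ is \'etale over the generic point of the special fibre. Let $\mathfrak{b}$ be the closure in $\PP^1_O$ of the sum of $h_*\Delta$ and the discriminant divisor of $h$. If the geometric special fibre of $\mathfrak{b}$ has all multiplicities at most $\nu$, then the monodromy field of $(C,\Delta)$ is tame.
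\end{lemma}
\begin{proof}
We may assume the residue characteristic is positive. Each closed point of $\PP^1_F$ specialises to a single geometric point. Hence the closed points of $\mathfrak{b}_F$ and of $\Delta$ have degree at most $\nu<p$ over $F$. They all become rational over a tame extension $O'$ of $O$.

The morphism $\cC\to\PP^1_O$ is finite and flat, and its discriminant divisor is at most $\mathfrak{b}$. Over the henselisation of $\PP^1_O$ at a closed point, consider a local factor of rank $n$. Its trace form has rank at most one on the geometric closed fibre. So its discriminant, restricted to the geometric special fibre, vanishes to order at least $n-1$. Thus $n\leq\nu+1<p$.

By blowing up rational points of the special fibre, we obtain a semistable model $\mathcal{P}\to\PP^1_{O'}$ on which the points of $\mathfrak{b}_F$ extend to disjoint sections. Take these sections and the special fibre as boundary. The cover $C$ is \'etale over $\mathcal{P}_{\triv}$. It is tame along every boundary component, because at each closed point it splits \'etale locally into covers of degree less than $p$. By purity, the normalisation of $\mathcal{P}$ in it is log smooth over $O'$. By Nakayama's theorem, wild inertia acts trivially on $H^1(-,\mathbb{Z}/3)$ of a dense open subset of $C_{\bar F}$. This group contains $H^1(C_{\bar F},\mathbb{Z}/3)$.
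\end{proof}

\begin{proof}[Proof of Theorem \ref{tamefibration}]
Enlarge $T$ to contain a nonconstant function, apply Theorem \ref{bounded}, and choose $\cH$ as in \S\ref{goodsection}. Let $P\to B$ be the bundle of lines in $\cH^d$, and let $r$ be its relative dimension. A point $g=(g_1,\dots,g_d)$ of $P$ and a point $y\in\PP^{d-1}$ determine $d-1$ linear combinations $a(g,y)$ of the $g_i$, well defined up to $\mathrm{GL}_{d-1}$. They are the pullbacks of the equations of $y$.

Let $\Sigma\subset P$ be the set of $g$ such that $a(g,y)$ is not good for some $y$. It is closed, since $\PP^{d-1}$ is proper. For fixed $y$, the map $g\mapsto a(g,y)$ is linear and surjective. So by Proposition \ref{codimension} the fibres of $\Sigma$ have codimension at least $c-d-(d-1)=b+1$. Hence $\dim\Sigma\leq r-1$.

By Bertini's theorem, there is a proper closed subset $\Sigma'\subset P_K$ such that every $g\notin\Sigma'$ has the following properties. The rational map $(g_1:\dots:g_d)$ to $\PP^{d-1}$ is dominant, with finite base locus. For generic $y$, the curve $\{a(g,y)=0\}$ is smooth and geometrically connected, lies in the smooth locus of $\cX_K$, and meets $\cD_K$ transversally.

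The scheme $P$ has an ample line bundle. By prime avoidance, we can successively choose $r$ ample divisors whose intersection misses both $\Sigma$ and $\Sigma'$. This intersection meets $P_K\cong\PP^r_K$. The closure in $P$ of one of its closed points on $P_K$ is an alteration of $B$ that is disjoint from $\Sigma$. Pass to this alteration. We obtain a section $g$ such that $a(g,y)$ is good at every geometric point of $\PP^{d-1}_B$.

Let $F$ be the function field of $\PP^{d-1}_B$. Let $C\subset\cX_F$ be the curve $\{a(g,y)=0\}$ over its generic point, and let $\Delta:=C\cap\cD_F$. Then (i) and (ii) hold; note that $\deg\Delta\geq3$ because $\cL^m$ is a cube.

For (iii), we may assume that $O$ is strictly henselian. It maps to $\PP^{d-1}_B$, so the equations of $C$ extend to a tuple $a$ over $O$ with good reduction. The residue field is infinite, so we can choose $h_0,h_1\in\cH\otimes O$ whose reductions witness this. The resulting $\pi:\cX_O\to\PP^d_O$ is finite. Over $\ell$, it restricts to a finite model of $h:=h_1/h_0:C\to\PP^1$ that is \'etale over the generic point of the special fibre. Since $C$ lies in the smooth locus, $\pi$ is flat over a neighbourhood of $\ell_{F'}$. Therefore the divisor $\mathfrak{b}$ of Lemma \ref{tamecurve} is the restriction to $\ell_O$ of the relative divisor $\Br(\pi)$ given by Lemma \ref{relativebranch}. Its special fibre has multiplicities at most $\nu$, and Lemma \ref{tamecurve} applies.
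\end{proof}

\section{Semistable reduction}\label{reduction}

\subsection{Log smooth reduction}
We now allow any $d\geq0$.

\begin{theorem}\label{logsmooth}
In the situation of the main theorem, assume that $B$ is a base and that $X\to B$ is projective. Then there are a regular alteration $B'\to B$ with a strict normal crossings divisor, and a projective log smooth morphism $X'\to B'$, such that $X'$ maps birationally to the main component of $X\times_BB'$ and $X'_{\triv}$ maps into $X\setminus Z$.
\end{theorem}

The proof follows the induction of \cite{AdJ,AK}. It uses Gabber's modification theorem in the following form \cite[Exp.~X, 1.1]{ILO}. Let $\cC\to S$ be a projective log smooth morphism of separated, excellent, log regular schemes. Let a finite group $G$ act on $\cC$ over $S$, generically freely, with inertia groups of invertible order. Then there is an equivariant projective modification $\cC'\to\cC$, with a log regular structure such that $\cC'_{\triv}$ maps into $\cC_{\triv}$ and $\cC'/G$ is log smooth over $S$.

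\begin{proof}
We argue by induction on $d$; note that $N(d,b)$ increases with $d$. If $d=0$, take $X'=B'$ to be a regular alteration of $X$ whose boundary contains the inverse image of $Z$.

Let $d\geq1$. Choose an immersion $X\subset\PP^n_A$ with no coordinate $x_i$ vanishing identically on $X$. Choose a form $q$ that vanishes on $Z$ but not on $X$. Let $T$ consist of the functions $x_i/x_0$ and $q/x_0^{\deg q}$.

It is enough to find a projective log smooth $X'\to B'$, with the required function field, such that the elements of $T$ are units on $X'_{\triv}$. Indeed, $X'$ is then log regular, so these elements are sections of $M_{X'}^{\mathrm{gp}}$ by \cite[11.6]{Kato}. The log blowup of the fractional ideal generated by the $x_i/x_0$ is log \'etale over $X'$ and maps to $\PP^n_B$. This map factors through the closed subscheme $X$, and the image of the trivial locus misses $Z$.

After an alteration of $B$, we have $F$, $C$ and $\Delta$ as in Theorem \ref{tamefibration}. For $d=1$ this is immediate: take $F=K$, and enlarge $K$ until the monodromy is trivial. Let $L/F$ be the monodromy field, with group $G$.

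By \cite[2.24]{dJ96}, the moduli space of smooth curves with at least three marked points and a level $3$ structure has a projective compactification over $\mathbb{Z}[1/3]$ that carries a stable pointed curve. Choose a normal $G$-equivariant model $Y_1$ of $L$, projective over $B$, that maps to this compactification. Put $Y_0:=Y_1/G$. Let $U\subset Y_0$ be a dense open subset over which $Y_1$ is \'etale, $(C,\Delta)$ extends to a smooth curve with an \'etale divisor, and the elements of $T$ are units off that divisor.

Apply the induction hypothesis to $Y_0\to B$ and $Y_0\setminus U$. We obtain a projective log smooth morphism $Y\to B'$ such that $Y_{\triv}$ maps into $U$. Replace $F$ by the function field of $Y$, replace $L$ by a compositum, and replace $G$ by the corresponding subgroup. Let $Y_L$ be the normalisation of $Y$ in $L$. It is \'etale over $Y_{\triv}$, and by Theorem \ref{tamefibration} (iii) it is tame at the generic points of the boundary. By purity, $Y_L\to Y$ is Kummer \'etale. In particular, $Y_L$ is log smooth over $B'$, and the inertia groups of $G$ on $Y_L$ have invertible order.

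Since $Y_L$ maps to $Y_1$, the pointed curve $(C,\Delta)_L$ extends to a stable pointed curve $\cC\to Y_L$. Stable extensions over a normal scheme are unique. So $G$ acts on $\cC$, permuting the sections, and over $(Y_L)_{\triv}$ the curve is the pullback of the smooth curve over $U$. Give $\cC$ the log structure defined by the sections and by the inverse image of the boundary of $Y_L$. Then $\cC\to Y_L$ is log smooth \cite[Exp.~VI, 1.9]{ILO}, and the elements of $T$ are units on $\cC_{\triv}$.

Gabber's theorem now applies to $\cC\to B'$. The quotient $X':=\cC'/G$ has function field $L(C)^G=F(C)$, and the elements of $T$ are units on $X'_{\triv}$.
\end{proof}

\subsection{Regularity of the total space}
What remains is combinatorial. We use two results of Adiprasito, Liu and Temkin.

The first is \cite[Theorem 2.7]{ALT}. Let $\Sigma_X\to\Sigma_B$ be a map of conical complexes. There is a complex $\Sigma_B'$, obtained from $\Sigma_B$ by a projective subdivision and passage to sublattices of finite index, and there is a projective subdivision $\Sigma_X'$ of $\Sigma_X\times_{\Sigma_B}\Sigma_B'$, with the following property. Both complexes are regular, and every ray generator of $\Sigma_X'$ maps to a ray generator of $\Sigma_B'$ or to $0$.

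The second is \cite[Lemma 3.7]{ALT}. Let $\Delta_i$ be standard simplices and let $a_{li}\geq0$ be integers. Then the Cayley polytope of the polytopes $\prod_ia_{li}\Delta_i$ has a projective unimodular triangulation. This will take the place of Kawamata's covering construction.

\begin{proof}[Proof of the main theorem]
By Nagata compactification and Chow's lemma, we may assume that $B$ is a base and $X\to B$ is projective. By Theorem \ref{logsmooth}, we may then assume that $B$ is regular with a strict normal crossings divisor, that $X\to B$ is log smooth, and that $Z$ lies in the boundary. After a log blowup, $X$ is also regular with a strict normal crossings divisor \cite{Niziol}. Let $\Sigma_X\to\Sigma_B$ be the associated map of conical complexes, and choose $\Sigma_X'\to\Sigma_B'$ as above.

Let $n$ be divisible by all the lattice indices occurring in $\Sigma_B'$. Choose a regular alteration $B'\to B$, with a strict normal crossings divisor containing the inverse image of $\partial B$, subject to two conditions. It dominates the log blowup defined by the subdivision of $\Sigma_B$. Its function field contains $n$-th roots of local equations, on a finite open covering, of all components of $\partial B$. Then $\Sigma_{B'}\to\Sigma_B$ factors through $\Sigma_B'$.

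The fs fibre product $X\times_BB'$ is log smooth over $B'$, hence log regular. It is therefore the normalisation of the main component of the ordinary fibre product. Its cones are cones of $\Sigma_X\times_{\Sigma_B}\Sigma_{B'}$, and this complex has the projective subdivision $\Sigma'':=\Sigma_X'\times_{\Sigma_B'}\Sigma_{B'}$.

Number the rays of $\Sigma_B'$ by $i\geq1$. Let $I_i$ be the set of rays of $\Sigma_X'$ over the $i$-th ray, and let $I_0$ be the set of rays mapping to $0$. Let $(a_{li})_i$ be the coordinates of the image in $\Sigma_B'$ of the $l$-th ray generator of $\Sigma_{B'}$. Then every cone of $\Sigma''$ is identified, compatibly with faces and lattices, with a face of the single cone
\[ \Big\{(x,s)\ :\ x_j\geq0,\ s_l\geq0,\ \sum_{j\in I_i}x_j=\sum_la_{li}s_l\ \text{ for all }i\geq1\Big\}. \]
This is the product of the orthant on $I_0$ with the cone over a Cayley polytope of the kind described above. A projective unimodular triangulation of that polytope induces a projective subdivision of $\Sigma''$ into regular cones. Each lattice point of a Cayley polytope lies over a vertex of the base simplex. So every ray generator of the subdivision maps to a ray generator of $\Sigma_{B'}$ or to $0$.

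Let $X'$ be the corresponding log blowup of $X\times_BB'$. It is log smooth over $B'$ and has regular cones, so it is regular with strict normal crossings boundary. The condition on ray generators says that $X'\to B'$ is semistable. The inverse image of $Z$ remains in the boundary.
\end{proof}

\begin{remark}
The dimension of the base enters the bound only in the proof of Theorem \ref{tamefibration}, where a multisection over all of $B$ has to avoid $\Sigma$. We do not know whether the main theorem holds with a bound depending on $d$ alone.
\end{remark}

\end{document}
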